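# Étale coverings and étale cohomology of tubes of $p$-adic analytic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a complete discretely valued field of mixed characteristic $(0,p)$ whose residue field has a finite $p$-basis. Let $X$ be the generic fibre of an affine special formal scheme $\operatorname{Spf}(A)$, for instance an open polydisc or a tube in an affinoid space. We show that $X$ and $\operatorname{Spec}A[1/p]$ have the same finite étale coverings and the same étale cohomology, $p$-torsion coefficients included. More generally, we prove the Riemann existence theorem and Artin's comparison theorem for all schemes of finite type over $A[1/p]$. As an application, every finite étale covering of a tube is defined by bounded functions, and connected semi-affinoid spaces are $K(\pi,1)$ spaces. The main tools are almost purity, syntomic cohomology and Gabber's local uniformization.

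## 1. Introduction

Throughout, $k$ is a complete discretely valued field of characteristic $0$, with valuation ring $R$ and residue field $\widetilde k$ of characteristic $p>0$. We assume that $[\widetilde k:\widetilde k^p]<\infty$, which holds for instance if $\widetilde k$ is perfect.

A *special $R$-algebra* is a quotient $A$ of some $R\langle T_1,\dots,T_a\rangle[[S_1,\dots,S_b]]$, with the $(p,S_1,\dots,S_b)$-adic topology. The algebra $\mathcal A=A[1/p]$ and Berthelot's generic fibre $X=\operatorname{Spf}(A)_\eta$ are called *semi-affinoid*. Examples are open polydiscs, tubes of closed subsets of the reduction of an affinoid space, and generic fibres of deformation rings. The space $X$ is usually not quasi-compact, whereas $\operatorname{Spec}\mathcal A$ is an excellent Noetherian scheme.

### A result of Florent Martin

Building on work of Bosch [Bos] and de Jong [dJ], Martin and Kappen proved that a reduced semi-affinoid algebra $\mathcal A$ is the ring of bounded analytic functions on $X$ [Mar, Theorem A.8]. It follows that

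$$\pi_0(X)=\pi_0(\operatorname{Spec}\mathcal A), \tag{1.1}$$

and Martin uses this to study the connectedness of tubes [Mar, §4.2]. Our purpose is to show that $\operatorname{Spec}\mathcal A$ also computes the fundamental group and the cohomology of $X$.

### Analytic coverings and algebraic coverings

By a *covering* we mean a finite étale morphism. The Riemann existence theorem for varieties over $k$ is due to Gabber and Lütkebohmert [Lüt]. For schemes of finite type over an *affinoid* algebra, coverings and cohomology were compared with their analytic counterparts by Huber, Hansen and Bhatt–Hansen [Hub, Han, BH]. For torsion prime to $p$, Berkovich computed the cohomology of tubes in $R$-schemes of finite type [Ber96], and proved finiteness theorems for general special formal schemes [Ber15].

These results do not control wild ramification near the boundary of $X$. That boundary is of characteristic $p$, and it is not clear a priori that a covering of $X$ carries any bounded function besides those coming from $X$. Over a base field of characteristic $p$, the open disc does have non-algebraic coverings (Example 7.4).

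### Main results

Let $\mathcal A$ be a semi-affinoid $k$-algebra and let $Y$ be a scheme of finite type over $\mathcal A$. Its analytification $Y^{\rm an}$ is an analytic space over $X$, equal to $X$ when $Y=\operatorname{Spec}\mathcal A$.

**Theorem 6.1.** *Analytification is an equivalence from the category of coverings of $Y$ to the category of coverings of $Y^{\rm an}$.*

**Theorem 5.2.** *For every constructible abelian sheaf $F$ on $Y$ and every $n$, the map $H^n(Y,F)\to H^n(Y^{\rm an},F^{\rm an})$ is an isomorphism.*

For example, the profinite fundamental group of the open unit polydisc over $\mathbb Q_p$ is that of $\operatorname{Spec}\mathbb Z_p[[S_1,\dots,S_b]][1/p]$. We know of no earlier proof of this, even for $b=1$. No smoothness or algebraizability is assumed, and the orders of the Galois groups and of the coefficients may be divisible by $p$.

**Corollary 7.1.** *Every covering of a semi-affinoid space is semi-affinoid, and every connected semi-affinoid space is a $K(\pi,1)$. If $\widetilde k$ is finite or separably closed, every finite local system of order prime to $p$ on a semi-affinoid space has finite cohomology groups.*

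The proofs have three ingredients.

- We construct bounded functions on a covering after pulling it back to a perfectoid tower. The approximation argument is modelled on Scholze's perfectoid Riemann extension theorem [Sch15], as used by André [And] and made quantitative by Bhatt [Bha]. We come back down with normalized traces in the manner of Tate [Tat]. As in [Lüt], characteristic $0$ enters through a bound on the different.
- We kill $p$-torsion cohomology classes on all members of an affinoid exhaustion by a single finite morphism. For this we apply syntomic cohomology [AMMN, BL, BM] to the product of their rings.
- Gabber's local uniformization, which Berkovich applied to special formal schemes in [Ber15], reduces both theorems to a normal crossings situation.

### Organisation of the paper

Section 2 introduces the local models, called standard algebras. Sections 3 and 4 treat their coverings and their cohomology. Theorems 5.2 and 6.1 are deduced by descent in sections 5 and 6. Section 7 contains the applications and a counterexample. The appendix proves the two lemmas which use syntomic cohomology.

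## 2. Semi-affinoid spaces and standard algebras

**2.1.** We use adic spaces. For semi-affinoid spaces, Berkovich's theory gives the same coverings and cohomology groups [Hub, §8.3]. Cohomology is étale cohomology, and $H^n(S,-)$ means $H^n(\operatorname{Spec}S,-)$ for a ring $S$.

Let $A$ be a special $R$-algebra. It is excellent (see [Mar, §3]). We write $X_A=\operatorname{Spf}(A)_\eta$. For $Y$ of finite type over $A$ we put $Y^{\rm an}=Y\times_{\operatorname{Spec}A}X_A$, which only depends on $Y[1/p]$. If $Y$ is proper over $A$, then $Y^{\rm an}$ is the generic fibre of the formal completion of $Y$. Besides (1.1), we use the following facts.

(a) The rigid points of $X_A$ are the maximal ideals of $A[1/p]$, with the same completed local rings [dJ, 7.1.9]. By excellence, if $Y$ is affine and $V$ is affinoid and étale over $Y^{\rm an}$, the morphism $\operatorname{Spec}\mathcal O(V)\to Y$ is therefore regular.

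(b) If $A$ is normal and $R$-flat, then $A=\mathcal O^\circ(X_A)$, the ring of functions bounded by $1$ [dJ, 7.4.1].

(c) Higher direct images of torsion sheaves under proper morphisms commute with analytification [Hub, 3.7.2].

(d) Theorem 5.2 holds when $\mathcal A$ is affinoid [BH, Proposition 3.7].

Elements $x_1,\dots,x_e$ of an $\mathbb F_p$-algebra $B$ form a *$p$-basis* if each element of $B$ equals $\sum_{0\le\alpha_i<p}c_\alpha^px^\alpha$ for unique $c_\alpha\in B$. This says that the relative Frobenius of $\mathbb F_p[x]\to B$ is bijective, so it is preserved by base change along any morphism of polynomial rings $\mathbb F_p[x]\to\mathbb F_p[y]$. A Noetherian ring with a $p$-basis is regular, by Kunz's theorem.

**Definition 2.2.** A *standard algebra* is an $R$-flat special $R$-algebra $A$, with elements $t_1,\dots,t_d$ and integers $1\le q\le r\le d$, such that:

1. $t_1\cdots t_q$ generates an ideal of definition;
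2. $p$ is a unit times a monomial $\varpi=t_1^{a_1}\cdots t_r^{a_r}$ with all $a_j\ge1$;
3. for each $j\le q$, the family $(t_i)_{i\ne j}$ is a $p$-basis of $A/t_j$.

Every maximal ideal of $A$ contains some $t_j$ with $j\le q$. Hence $A$ is regular, and $t_1\cdots t_d$ defines a strict normal crossings divisor. For $j\le q$, the $t_j$-adic completion of $A$ is standard with $q=1$, after renumbering. For $N\ge1$, the finite free $A$-algebra

$$A_{(N)}=A\otimes_{\mathbb Z[t_1,\dots,t_d]}\mathbb Z[t_1^{1/N},\dots,t_d^{1/N}]$$

is standard, with coordinates $t_i^{1/N}$. We let $A_\infty$ be the $p$-adic completion of $\bigcup_eA_{(p^e)}$.

**Lemma 2.3.** *For $e\geq0$, the map $x\mapsto x^p$ induces an isomorphism $A_{(p^{e+1})}/\varpi^{1/p}\to A_{(p^e)}/p$. The ring $A_\infty$ is perfectoid.*

*Proof.* We may take $e=0$. Injectivity follows from the normality of $A_{(p)}$. Surjectivity means that the monomials $t^\alpha$, $0\le\alpha_i<p$, generate $A/p$ over its $p$-th powers. By (3) they generate $A/(p,t_j^p)$ over its $p$-th powers for each $j\le q$. The Frobenius of $A/p$ is finite because $[\widetilde k:\widetilde k^p]<\infty$, so Nakayama's lemma applies. The last assertion follows by [BMS, Lemma 3.10]. ∎

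**2.4.** Let $A$ be standard with $q=1$, and put $\tau=t_2\cdots t_r$. Then $X_A$ is the increasing union of the affinoid domains

$$X_m=\{|t_1|^m\le|\tau|\},\qquad m\ge1 .$$

We construct coverings of the $X_m$ with regular affine models. Map $\mathbb Z[t]$ to $\mathbb Z[s_1,\dots,s_d]$ by

$$t_1=s_1s_2\cdots s_r,\qquad t_j=s_j^m\quad(2\le j\le r),\qquad t_j=s_j\quad(j>r).$$

Put $C_m=A[t_2^{1/m},\dots,t_r^{1/m}]$, and let $A^{[m]}$ be the $p$-adic completion of

$$A\otimes_{\mathbb Z[t]}\mathbb Z[s]=C_m[s_1]/(s_1s_2\cdots s_r-t_1).$$

This ring embeds in $C_m[1/p]$, since $t_1$ is a nonzerodivisor modulo $s_2\cdots s_r$ in $C_m$. Its $p$-adic, $t_1$-adic and $(s_1\cdots s_r)$-adic topologies agree. For $j\le r$, its quotient by $s_j$ is

$$(A/t_1)\otimes_{\mathbb F_p[t_2,\dots,t_d]}\mathbb F_p[s_i: i\ne j].$$

So $A^{[m]}$ is standard, with coordinates $s_i$ and $q=r$. Its generic fibre $Z_m$ is the preimage of $X_m$ in $X_{C_m}$. It is a covering of $X_m$ of degree $m^{r-1}$, and $\mathcal O^\circ(Z_m)=A^{[m]}$.

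Let $N$ be prime to $m$. We write $X_{m,N}$ and $Z_{m,N}$ for the spaces attached in the same way to $A_{(N)}$. We have $(A_{(N)})^{[m]}=(A^{[m]})_{(N)}$. There is a permutation $\alpha\mapsto\beta$ of $(\frac1N\mathbb Z\cap[0,1))^d$, fixing $0$, such that

$$t^\alpha=s^\beta\cdot(\text{a monomial in }s_2,\dots,s_r\text{ dividing }\tau). \tag{2.1}$$

In particular $X_{m,N}$ and $Z_{m,N}$ are the base changes of $X_m$ and $Z_m$ along $A\to A_{(N)}$.

**2.5.** Let $A$ be special, with an ideal of definition $J\ni p$, and let $Y$ be of finite type over $A$. For an affine open $U\subset Y$ and a closed subset $Z\subset V(J\mathcal O_Y)$, let $\widehat{\mathcal O}(U,Z)$ be the completion of $\mathcal O(U)$ along $U\cap Z$. It is a special $R$-algebra. When $Z=V(J\mathcal O_Y)$ we write $\widehat{\mathcal O}(U)$.

**Lemma 2.6.** *Let $Y$ be integral and proper over $A$, and let $D\subsetneq Y$ be a closed subset containing $V(p)$. There are a proper surjection $Y'\to Y$, with $Y'$ integral and normal, and a finite affine open cover $(U_a)$ of $Y'$ with the following property. Whenever $\widehat{\mathcal O}(U_a)\ne0$, the morphism $\operatorname{Spec}\widehat{\mathcal O}(U_a)\to Y$ factors through the spectrum of a $J$-adic standard $A$-algebra $B_a$, in which the preimage of $D$ is $V(t_1\cdots t_{r'})$ for some $r'\ge r$.*

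*Proof.* After a blow-up, $V(J)\subset V(p)\subset D$ are supports of Cartier divisors. Gabber's theorem [ILO, VII, 1.1] provides an h-cover of $Y$ by finitely many regular integral schemes $Y_i$, dominant and of finite type over $Y$, on which $D$ becomes a strict normal crossings divisor.

Let $y$ be a closed point of $V(J\mathcal O_{Y_i})$. Choose regular parameters $t_1,\dots,t_c$ at $y$ such that $V(J)$, $V(p)$ and $D$ are defined set-theoretically by $t_1\cdots t_q$, $t_1\cdots t_r$ and $t_1\cdots t_{r'}$. Let $t_{c+1},\dots,t_d$ lift a $p$-basis of the residue field of $y$. For $j\le q$, the scheme $V(t_j)$ is regular and of finite type over $\widetilde k$ near $y$. The $t_i$ with $i\ne j$ form a $p$-basis of its local ring at $y$, hence of a neighbourhood. So $\widehat{\mathcal O}(V)$ is standard for a small affine neighbourhood $V$ of $y$.

Finitely many such $V$, together with the $Y_i\setminus V(J)$, form an h-cover of $Y$. By [Voe, Theorem 3.1.9] it is refined by an open cover of a proper surjective $Y$-scheme. We take for $Y'$ the normalization of a dominant irreducible component of the latter. ∎

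## 3. Bounded functions on coverings of tubes

**Lemma 3.1.** *Let $S$ be a normal excellent ring without $p$-torsion, and let $S'$ be its integral closure in a finite étale $S[1/p]$-algebra of degree at most $n$. If $x\in S'[1/p]$ satisfies $\operatorname{Tr}(xS')\subset S$, then $p^{2\cdot n!}x\in S'$.*

*Proof.* We localize and complete at the height one primes containing $p$. We must then show that the different of an extension $L/F$ of degree at most $n$ of complete discretely valued fields of characteristic $(0,p)$ divides $p^{2\cdot n!}$.

Inertia groups are solvable. So the Galois closure of $L/F$ is an unramified extension followed by at most $n!$ extensions of prime degree. By transitivity of the different, it suffices to see that the different divides $p^2$ when $[L:F]$ is a prime $\ell$.

In that case $\mathcal O_L=\mathcal O_F[y]$, where $y$ is a uniformizer or lifts a generator of a residue extension of degree $\ell$. In both cases $|\sum_{i<\ell}c_iy^i|=\max|c_i||y|^i$ for $c_i\in F$, and $|y|^{\ell-1}\ge|p|$. If $P$ is the minimal polynomial of $y$, we get $|P'(y)|\ge|\ell y^{\ell-1}|\ge|p|^2$. ∎

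**3.2.** Let $A$ be a standard algebra, let $X=X_A$, and let $X'\to X$ be a covering of degree $n$. Put $f=t_1\cdots t_q$ and $g_m=f^m/\varpi$. The affinoid domains $U_m=\{|g_m|\le1\}$ exhaust $X$. Let $U'_m$ be the preimage of $U_m$ in $X'$, and set

$$\mathcal B_m=\mathcal O(U'_m)\widehat\otimes_AA_\infty=\widehat{\bigoplus_{\alpha}}\ \mathcal O(U'_m)\,t^\alpha,\qquad\alpha\in(\mathbb Z[1/p]\cap[0,1))^d .$$

The coefficient of $t^0$ defines continuous retractions $\lambda:\mathcal B_m\to\mathcal O(U'_m)$, compatible with restriction.

The ring $\mathcal B_m$ is finite étale over a rational localization of the perfectoid Tate ring $A_\infty[1/p]$. By almost purity it is perfectoid [Sch12; KL, 3.6.14 and 3.6.21]. Let $|\cdot|_m$ be its spectral norm and $\mathcal B_m^\circ$ its unit ball. For $m\le M$, the ring $\mathcal B_m$ is the rational localization of $\mathcal B_M$ defined by $|g_m|\le1$. Put

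$$\mathcal H=\{h\in\varprojlim\mathcal B_m\ :\ \sup_m|h|_m<\infty\}.$$

This is a $k$-algebra containing all the $g_m^\beta$ with $\beta\in\mathbb Z[1/p]_{\ge0}$.

**Lemma 3.3.** *The image of $\mathcal H$ is dense in each $\mathcal B_m$.*

*Proof.* *Step 1.* Let $m\le M$. We claim that every $h\in\mathcal B_m$ with $|h|_m<1$ is a limit of finite sums

$$\sum_\beta b_\beta\,g_m^\beta,\qquad b_\beta\in\mathcal B_M^\circ,\quad\beta\in\mathbb Z[1/p]_{\ge0}.$$

This is [Sch12, Lemma 6.4] over a perfectoid field. In general, tilting commutes with rational localization. So the closure of $\mathcal B_M^{\flat\circ}[g_m^\flat]$ is open in $\mathcal B_m^\flat$, and contains $(\varpi^\flat)^c\mathcal B_m^{\flat\circ}$ for some $c$. Taking $p$-power roots and using $\mathcal B_m^{\flat\circ}/\varpi^\flat=\mathcal B_m^\circ/\varpi$, we get

$$\varpi^\varepsilon\mathcal B_m^\circ\subset\mathcal B_M^\circ[g_m^{1/p^\infty}]+\varpi\mathcal B_m^\circ$$

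for every $\varepsilon\in\mathbb Z[1/p]\cap(0,1)$. Iterating this inclusion proves the claim.

*Step 2.* Let $\delta>0$, let $M\le M'$, and let $h\in\mathcal B_M$ with $|h|_M<1$. We claim that there is $h'\in\mathcal B_{M'}$ with

$$|h'|_{M'}\le|p|^{-\delta},\qquad|h'-h|_m\le|p|^{\delta(M/m-1)}\quad\text{for all }m\le M .$$

By Step 1, we can approximate $h$ within $|p|^{\delta M}$ by a finite sum $\sum b_\beta g_M^\beta$ with $b_\beta\in\mathcal B_{M'}^\circ$. Let $h'$ be the sum of the terms with $\beta\le\delta$. The first estimate holds because $|g_M|\le|p|^{-1}$ on $X$. The second holds because $|g_M|\le|p|^{M/m-1}$ on $U_m$.

*Step 3.* Fix $m_0$, and let $h_0\in\mathcal B^\circ_{6m_0}$. We claim that there is $h\in\mathcal H$ with $|h-h_0|_{m_0}\le|p|^2$. Put

$$M_j=6m_0p^{2j},\qquad\delta_j=p^{-j},\qquad c_j=2\sum_{i<j}\delta_i\le4 .$$

Suppose that $h_j\in\mathcal B_{M_j}$ satisfies $|h_j|_{M_j}\le|p|^{-c_j}$. We apply Step 2 to $\varpi^{c_j+\delta_j}h_j$ with $\delta=\delta_j$, and divide the result by $\varpi^{c_j+\delta_j}$. This gives $h_{j+1}\in\mathcal B_{M_{j+1}}$ with

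$$|h_{j+1}|_{M_{j+1}}\le|p|^{-c_{j+1}},\qquad|h_{j+1}-h_j|_m\le|p|^{6p^jm_0/m-4}\quad(m\le M_j).$$

So $(h_j)$ converges in every $\mathcal B_m$. Its limit $h$ satisfies $|h|_m\le|p|^{-4}$ for all $m$, and $|h-h_0|_{m_0}\le|p|^2$.

*Step 4.* By Step 1, an element of $p\mathcal B_{m_0}^\circ$ is within $|p|^2$ of a finite sum $\sum b_\beta g_{m_0}^\beta$ with $b_\beta\in\mathcal B_{6m_0}^\circ$. Applying Step 3 to each $b_\beta$ gives $p\mathcal B^\circ_{m_0}\subset\mathcal H+p^2\mathcal B^\circ_{m_0}$. Since $\mathcal H$ is a $k$-vector space, it is dense. ∎

**Lemma 3.4.** *For $h\in\mathcal H$, the analytic function $\lambda(h)$ is bounded on $X'$.*

*Proof.* We may assume that $|h|_m\le1$ for all $m$. The space $X$ is the union of the generic fibres of the $t_j$-adic completions of $A$, for $j\le q$. Let $Z=Z_m$ be one of the affinoid spaces attached in 2.4 to one of these completions, with $m$ prime to $p$. The images of such spaces $Z$ cover $X$. Put $Z'=Z\times_XX'$, $S=\mathcal O^\circ(Z)$ and $S'=\mathcal O^\circ(Z')$.

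By (2.1), we have $\mathcal O(Z)\widehat\otimes_AA_\infty=S_\infty[1/p]$, and the coefficient of $t^0$ is the coefficient of $s^0$. Thus $\lambda(S_\infty)=S$.

The element $h$ gives a power-bounded element of the finite étale $S_\infty[1/p]$-algebra $\mathcal O(Z')\widehat\otimes_AA_\infty$. For $c\in S'$, the trace $\operatorname{Tr}(ch)$ is therefore power-bounded in $S_\infty[1/p]$. As $S_\infty$ is perfectoid, $p\operatorname{Tr}(ch)\in S_\infty$ [BMS, Lemma 3.21]. The trace commutes with $\lambda$, so

$$\operatorname{Tr}(c\cdot p\lambda(h))\in S\qquad\text{for all }c\in S'.$$

By Lemma 3.1, $|\lambda(h)|\le|p|^{-1-2\cdot n!}$ on $Z'$. This bound is independent of $Z$. ∎

**Proposition 3.5.** *If $A$ is standard, every covering of $X_A$ is the analytification of a covering of $\operatorname{Spec}A[1/p]$.*

*Proof.* We may assume that $A$ is a domain, and keep the notation of 3.2. Let $B=\mathcal O^\circ(X')$. By Lemmas 3.3 and 3.4, $B[1/p]$ is dense in $\mathcal O(U'_m)$. Submodules of finite modules over an affinoid algebra are closed, so

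$$B\otimes_A\mathcal O(U_m)\longrightarrow\mathcal O(U'_m) \tag{3.1}$$

is surjective.

Choose $b_1,\dots,b_n\in B$ giving a basis of the fibre algebra at one rigid point. By 2.1(b), the trace maps $B$ to $A$. So $\Delta=\det(\operatorname{Tr}(b_ib_j))$ is a nonzero element of $A$. By flatness it is a nonzerodivisor in $\mathcal O(U_m)$ and in $\mathcal O(U'_m)$. After inverting $\Delta$, the $b_i$ form a basis of $\mathcal O(U'_m)$ over $\mathcal O(U_m)$.

It follows that $b\mapsto(\operatorname{Tr}(bb_i))_i$ embeds $B$ in $A^n$. Hence $B$ is finite over $A$, and $B[1/\Delta]$ is free on the $b_i$. The map (3.1) is thus bijective after inverting $\Delta$. Its source embeds in $\mathcal O(U_m)^n$ by flatness, so it has no $\Delta$-torsion. Therefore (3.1) is bijective, and $X'=X_B$. Finally, $B[1/p]$ is étale over $A[1/p]$ by 2.1(a). ∎

## 4. Cohomology of standard tubes

In this section $A$ is a standard algebra with $q=1$ which contains a primitive $p$-th root of unity. We use the notation of 2.4.

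**Proposition 4.1.** *Let $\ell$ be a prime and let $\xi\in H^n(X_A,\mathbb F_\ell)$. There is a finite injective morphism $A\to A'$ such that the pull-back of $\xi$ to $X_{A'}$ comes from $H^n(A'[1/p],\mathbb F_\ell)$.*

For $n=0$ this is (1.1). For $n=1$ it follows from Proposition 3.5, since a torsor becomes trivial over itself. Assume that $n\ge2$. From now on $m$ and $M$ run through the positive integers prime to $p\ell$. We use the exact sequence

$$0\to{\varprojlim}^1H^{n-1}(X_m,\mathbb F_\ell)\to H^n(X_A,\mathbb F_\ell)\to\varprojlim H^n(X_m,\mathbb F_\ell)\to0. \tag{4.1}$$

### The case $\ell=p$

**Lemma 4.2.** *The map $\operatorname{Pic}(X_m)[p]\to\operatorname{Pic}(X_{m,p^2})$ is zero.*

*Proof.* The degree of $Z_{m,p^2}\to X_{m,p^2}$ is prime to $p$, so we may replace $X_m$ by $Z_m$. Put $S=A^{[m]}$. As $S$ is regular, a $p$-torsion line bundle on $S[1/p]$ extends to a line bundle $L$ on $S$. Then $L^{\otimes p}=\mathcal O(E)$ for a divisor $E$ supported on $V(s_1\cdots s_r)$.

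On $S_{(p)}$ we have $E=pE'$, so $L(-E')$ is a $p$-torsion line bundle there. By Lemma 2.3, the map $S_{(p)}/p\to S_{(p^2)}/\varpi^{1/p}$ is the Frobenius followed by an isomorphism. Hence $L(-E')$ is trivial over $S_{(p^2)}/\varpi^{1/p}$, and over $S_{(p^2)}$ by completeness. ∎

**Lemma 4.3.** *We have ${\varprojlim}^1\,\mathcal O(X_m)^\times/p=0$.*

*Proof.* Put $S_m=\mathcal O^\circ(X_m)$, a normal Noetherian ring. Let $E_m$ be the image of $S_m^\times$ in $\mathcal O(X_m)^\times/p$. Taking divisors shows that $\mathcal O(X_m)^\times/S_m^\times$ is finitely generated. So $E_m$ has finite index, and it suffices to show that $(E_m)$ satisfies the Mittag-Leffler condition.

We claim that $S_M\subset A+p^3S_m$ for $M\gg m$. We have $S_M\subset A^{[M]}$, and $A^{[M]}$ is topologically spanned over $A$ by the monomials in $s$. Apply the normalized trace of $Z_M\to X_M$. We see that $S_M$ is topologically spanned by the Laurent monomials $t^\gamma$ with

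$$\gamma_1\ge0,\qquad\gamma_j\ge-\gamma_1/M\quad(2\le j\le r),\qquad\gamma_j\ge0\quad(j>r).$$

If some $\gamma_j$ is negative then $\gamma_1\ge M$, and on $X_m$ we have

$$|t^\gamma|\le|t_1|^{\gamma_1}|\tau|^{-\gamma_1/M}\le|t_1|^{\gamma_1(1-m/M)}\le|t_1|^{M-m}.$$

Since $\sup_{X_m}|t_1|<1$, the claim follows.

Let $x\in S_M^\times$, and write $x=a+p^3y$ with $a\in A$ and $y\in S_m$. Then $a$ is a unit in $S_m$, hence in $A^{[m]}/s_1=C_m/t_1$, hence in $A$. The quotient $x/a\in1+p^3S_m$ is a $p$-th power. So for $M\gg m$ the image of $E_M$ in $E_m$ is the image of $A^\times$. ∎

*Proof of Proposition 4.1 for $\ell=p$.* Let $j\ge2$. By 2.1(d), $H^j(Z_m,\mathbb F_p)=H^j(A^{[m]}[1/p],\mathbb F_p)$. By Lemma A.2, every element of $\prod_mH^j(Z_m,\mathbb F_p)$ vanishes in $\prod_mH^j(Z_{m,p^e},\mathbb F_p)$ for some $e$. The same holds with $X$ in place of $Z$, because the degrees $m^{r-1}$ are prime to $p$.

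We use this with $j=n$. After replacing $A$ by some $A_{(p^e)}$, the class $\xi$ lies in the first term of (4.1), which is a quotient of $\prod_mH^{n-1}(X_m,\mathbb F_p)$. If $n\ge3$, a second application kills $\xi$.

If $n=2$, we identify $\mathbb F_p$ with $\mu_p$. By the Kummer sequence and Lemma 4.2, the map of projective systems $H^1(X_m,\mu_p)\to H^1(X_{m,p^2},\mu_p)$ factors through $\mathcal O(X_{m,p^2})^\times/p$. By Lemma 4.3 for $A_{(p^2)}$, it induces zero on ${\varprojlim}^1$. ∎

### The case $\ell\ne p$

*Proof of Proposition 4.1 for $\ell\ne p$.* We omit the coefficients $\mathbb F_\ell$, and put $N=\ell^r$.

Let $S=A^{[m]}$, let $\iota:\operatorname{Spec}S[1/p]\to\operatorname{Spec}S$ be the inclusion, and let $K_S$ be the cone of $\mathbb F_\ell\to R\iota_*\mathbb F_\ell$. By absolute purity [ILO, XVI, §3], the cohomology sheaves of $K_S$ lie in degrees $1,\dots,r$, and are locally generated by products of Kummer classes of $s_1,\dots,s_r$. So pull-back from $K_S$ to $K_{S_{(\ell)}}$ is zero on cohomology sheaves. A composite of $r$ such maps is zero in the derived category. Hence passing from $S$ to $S_{(N)}$ induces zero on the kernel and on the cokernel of $H^j(S)\to H^j(Z_m)$.

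The ring $S/t_1=(C_m/t_1)[s_1]/(s_1\cdots s_r)$ is graded by the degree in $s_1$, with degree zero part $C_m/t_1$. Homotopy invariance and Gabber's affine base change theorem [Gab] give $H^j(S)=H^j(C_m)$. The finite flat morphism $A\to C_m$ has degree prime to $\ell$. Using its trace, we deduce that passing from $A$ to $A_{(N)}$ induces zero on the kernel and on the cokernel of $H^j(A)\to H^j(X_m)$, for every $m$.

Thus the pull-back to $X_{m,N}$ of any $y\in H^j(X_m)$ lifts to $H^j(A_{(N)})$, and the image of this lift in $H^j(A_{(N^2)})$ only depends on $y$. So the map of projective systems $H^j(X_m)\to H^j(X_{m,N^2})$ factors through the constant system $H^j(A_{(N^2)})$. By (4.1), over $A_{(N^2)}$ the class $\xi$ is the sum of a class from $H^n(A_{(N^2)})$ and a class in ${\varprojlim}^1$. The latter vanishes over $A_{(N^4)}$. ∎

## 5. Analytic cohomology and algebraic cohomology

Fix a prime $\ell$. For a scheme $Y$ proper over a special $R$-algebra, let $\mathcal C(Y)$ be the cone of

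$$R\Gamma(Y[1/p],\mathbb F_\ell)\to R\Gamma(Y^{\rm an},\mathbb F_\ell).$$

We write $\mathcal C(A)$ for $\mathcal C(\operatorname{Spec}A)$. Limits of complexes are homotopy limits.

**Proposition 5.1.** *We have $\mathcal C(Y)=0$.*

*Proof.* We begin with two descent properties. Let $(U_a)$ be a finite affine open cover of $Y$, and let $(Z_b)$ be a finite closed cover of $V(J\mathcal O_Y)$. For nonempty sets of indices $I$ and $K$, let $U_I$ and $Z_K$ be the corresponding intersections. Then

$$\mathcal C(Y)=\lim_{I,K}\ \mathcal C(\widehat{\mathcal O}(U_I,Z_K)). \tag{5.1}$$

On the algebraic side this is Lemma A.3. On the analytic side, the generic fibre of $\widehat{\mathcal O}(U_I,Z_K)$ is the tube of $U_I\cap Z_K$ in $Y^{\rm an}$ [dJ, 7.2.5], so this is descent for an open cover.

Next, let $Y$ be proper over $A$ with $Y[1/p]\to\operatorname{Spec}A[1/p]$ surjective, and let $Y^\bullet$ be its Čech nerve. Cohomological descent for proper surjections and 2.1(c) give

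$$\mathcal C(A)=\lim\mathcal C(Y^\bullet). \tag{5.2}$$

By (5.1) it suffices to prove that $H^n\mathcal C(A)=0$ for all special $A$. We argue by induction on $n$, the case $n<0$ following from (1.1). Let $n\ge0$, and assume the result in degrees $<n$. By (5.1), all the complexes $\mathcal C(Y)$ then lie in degrees $\ge n$. So (5.1) and (5.2) give injections

$$H^n\mathcal C(Y)\hookrightarrow\prod_{a,b}H^n\mathcal C(\widehat{\mathcal O}(U_a,Z_b)),\qquad H^n\mathcal C(A)\hookrightarrow H^n\mathcal C(Y). \tag{5.3}$$

Let $c\in H^n\mathcal C(A)$. By the second injection, we may assume that $A$ is an $R$-flat domain containing a primitive $p$-th root of unity, and we may replace it by any finite extension domain. The absolute integral closure of $A[1/p]$ is a domain with strictly henselian local rings, so it has no higher cohomology with constant coefficients. We may therefore assume that $c$ maps to zero in $H^{n+1}(A[1/p],\mathbb F_\ell)$. Then $c$ is the image of some $\xi\in H^n(X_A,\mathbb F_\ell)$.

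Apply Lemma 2.6 to $\operatorname{Spec}A$ and $D=V(p)$. By (5.3), it suffices to show that $c$ vanishes over each $B_a$. So we may assume that $A$ is standard. The first injection, for the closed cover by the $V(t_j)$ with $j\le q$, reduces us to the case $q=1$. By Proposition 4.1, $c$ vanishes over a finite extension of $A$. By the second injection, $c=0$. ∎

**Theorem 5.2.** *Let $Y$ be of finite type over a semi-affinoid $k$-algebra $\mathcal A$, and let $F$ be a constructible abelian sheaf on $Y$. Then $H^n(Y,F)\to H^n(Y^{\rm an},F^{\rm an})$ is an isomorphism for all $n$.*

*Proof.* Write $\mathcal A=A[1/p]$, and suppose first that $Y$ is proper over $\mathcal A$. By Nagata's theorem, $Y$ is the generic fibre of a proper $A$-scheme. So Proposition 5.1 settles the case of constant $F$. Any constructible $F$ has a right resolution by finite sums of sheaves $g_*M$, with $g$ finite and $M$ finite constant [SGA4, IX, 2.14]. We conclude by 2.1(c).

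In general, Zariski descent reduces us to the case where there is an open immersion $j:Y\to\overline Y$ with $\overline Y$ proper over $\mathcal A$. The complex $Rj_*F$ is bounded and constructible [ILO, XIII]. By the proper case, it remains to show that $(Rj_*F)^{\rm an}=Rj^{\rm an}_*F^{\rm an}$.

Let $V$ be affinoid and étale over the analytification of an affine open of $\overline Y$, and put $W=\operatorname{Spec}\mathcal O(V)$. By 2.1(a), $W\to\overline Y$ is a regular morphism of $\mathbb Q$-schemes. Regular base change [ILO, XIV, 2.5.3] and two applications of 2.1(d) give

$$R\Gamma(V,(Rj_*F)^{\rm an})=R\Gamma(W,Rj_*F)=R\Gamma(W\times_{\overline Y}Y,F)=R\Gamma(V,Rj_*^{\rm an}F^{\rm an}).$$

Such $V$ generate the étale topology of $\overline Y^{\rm an}$. ∎

## 6. The Riemann existence theorem

**Theorem 6.1.** *Let $Y$ be of finite type over a semi-affinoid $k$-algebra $\mathcal A$. Analytification is an equivalence from the category of coverings of $Y$ to the category of coverings of $Y^{\rm an}$.*

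*Proof.* *Step 1.* A morphism between coverings $Y_1$ and $Y_2$ is the same as an open and closed subset of $Y_1\times_YY_2$ of degree one over $Y_1$. So Theorem 5.2 in degree $0$ shows that the functor is fully faithful, for all $\mathcal A$ and $Y$. We call a covering of $Y^{\rm an}$ *algebraic* if it lies in the essential image.

*Step 2.* By Step 1, algebraicity is local for the Zariski topology of $Y$. It can also be checked after a proper surjection $g:Y'\to Y$. Indeed, suppose that $g^*E$ is algebraic. Its descent datum is algebraic by Step 1, and is effective by [SGA1, IX, 4.12]. We get a covering $E_0$ of $Y$ and an isomorphism $g^*E_0^{\rm an}\simeq g^*E$ compatible with the descent data. Its graph descends to an open and closed subset of $E_0^{\rm an}\times_{Y^{\rm an}}E$, because $g^{\rm an}$ is universally closed and surjective. So $E\simeq E_0^{\rm an}$.

*Step 3.* Let $B$ be standard and let $V=\operatorname{Spec}B[1/(t_1\cdots t_{r'})]$, with $r'\ge r$. We show that a covering $E$ of $V^{\rm an}$ is algebraic. Let $n$ bound its degree, and put $N=n!$.

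In characteristic $0$, a covering of the complement of a nowhere dense analytic subset of a normal rigid space extends uniquely to a finite normal branched covering ([Han, Theorem 1.6], based on [Lüt]). So $E$ extends to a finite space over $X_B$. For an affinoid open $U\subset X_B$, the ring $\mathcal O(U)$ is a regular $\mathbb Q$-algebra in which the $t_i$ define a normal crossings divisor. By Abhyankar's lemma and purity of the branch locus, the normalized pull-back of this finite space to $X_{B_{(N)}}$ is étale. It is algebraic by Proposition 3.5. By Step 2, $E$ is algebraic.

*Step 4.* Let $E$ be a covering of $Y^{\rm an}$, and write $\mathcal A=A[1/p]$. By Step 2, we may assume that $Y$ is a dense open subset of an integral proper $A$-scheme $\overline Y$. Apply Lemma 2.6 with $D=\overline Y\setminus Y$. By Step 2 again, we may assume that $\overline Y$ is normal and itself has an open cover $(U_a)$ as in that lemma.

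The ring $\widehat{\mathcal O}(U_a)$ is normal by excellence. Let $V_a$ be the preimage of $Y$ in its spectrum; it is a dense open subset. The $V_a^{\rm an}$ form an open cover of $Y^{\rm an}$. By Step 3 for $B_a$, the restriction of $E$ to $V_a^{\rm an}$ comes from a covering $E_a$ of $V_a$. Let $N_a$ be the normalization of $\widehat{\mathcal O}(U_a)$ in $E_a$, which is a finite algebra.

The maps $\widehat{\mathcal O}(U_a)\to\widehat{\mathcal O}(U_a\cap U_{a'})$ are regular, and normalization commutes with regular base change. So by Step 1 the $N_a$ glue to a coherent algebra on the formal completion of $\overline Y$. By Grothendieck's existence theorem, this algebra comes from a finite $\overline Y$-scheme $\overline E$.

The morphism $\coprod_a\operatorname{Spec}\widehat{\mathcal O}(U_a)\to\overline Y$ is flat, and its image contains all closed points. It is thus faithfully flat, and $\overline E$ is étale over $Y$. By construction, the isomorphisms between $\overline E^{\rm an}$ and $E$ over the $V_a^{\rm an}$ agree on overlaps. So $E$ is algebraic. ∎

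## 7. Additional remarks

**Corollary 7.1.** *Let $X$ be a semi-affinoid space with algebra $\mathcal A$.*

1. *Every covering of $X$ is semi-affinoid.*
2. *If $X$ is connected, its profinite fundamental group is $\pi_1(\operatorname{Spec}\mathcal A)$, and $H^n(\pi_1(X),L_x)=H^n(X,L)$ for every finite local system $L$ and every $n$, where $x$ is the base point.*
3. *If $\widetilde k$ is finite or separably closed, then $H^n(X,L)$ is finite for every finite local system $L$ on $X$ of order prime to $p$.*

*Proof.* Theorem 6.1 gives (1) and the first part of (2). It also shows that $L$ comes from $\operatorname{Spec}\mathcal A$, so that $H^n(X,L)=H^n(\mathcal A,L)$ by Theorem 5.2. Write $\mathcal A=A[1/p]$. Since $A$ is Noetherian and $p$-henselian, $\operatorname{Spec}\mathcal A$ is a $K(\pi,1)$ by a theorem of Achinger [Ach, §6]. This gives (2).

For (3), let $j:\operatorname{Spec}\mathcal A\to\operatorname{Spec}A$ be the inclusion and let $J$ be the largest ideal of definition. By [Gab], $H^n(\mathcal A,L)=H^n(A/J,Rj_*L)$. The complex $Rj_*L$ is constructible [ILO, XIII], and $A/J$ is of finite type over $\widetilde k$. ∎

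**Corollary 7.2.** *Let $\mathcal A$ be a normal semi-affinoid domain with associated space $X$. Let $X'\to X$ be finite and surjective, with $X'$ normal and connected. Then $X'$ comes from a finite $\mathcal A$-algebra if and only if the branch locus is contained in the zero set of a nonzero bounded function.*

*Proof.* The condition is necessary by generic étaleness. Conversely, such a function $g$ belongs to $\mathcal A$ by [Mar, Theorem A.8]. By Theorem 6.1, the part of $X'$ where $g\ne0$ comes from a finite étale $\mathcal A[1/g]$-algebra. The normalization of $\mathcal A$ in this algebra has analytification $X'$, by the uniqueness in [Han, Theorem 1.6]. ∎

**Corollary 7.3.** *Let $\mathfrak X$ be a normal $R$-flat special formal scheme, not necessarily affine. Every covering of $\mathfrak X_\eta$ is the generic fibre of a normal formal scheme finite over $\mathfrak X$.*

*Proof.* Apply Theorem 6.1 on affine open subsets, and glue the normalizations as in Step 4 of its proof. ∎

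**Example 7.4.** Both theorems fail over $\mathbb F_p((\pi))$. The series

$$h=\sum_{p\nmid n}h_nT^n,\qquad h_n=\pi^{-\lfloor\sqrt n\rfloor},$$

converges on the open unit disc. Suppose that the covering $y^p-y=h$ is algebraic. By (1.1), which holds in any characteristic, so is its Galois action. Hence $h=b+z^p-z$, with $b$ bounded and $z=\sum z_nT^n$ analytic on the disc. Choose $n$ prime to $p$ with $|h_n|>\max(1,|b|_{\sup})$. Comparing coefficients gives $|z_{np^e}|=|h_n|^{p^e}$ for all $e$. The radius of convergence of $z$ is then at most $|h_n|^{-1/n}<1$, a contradiction.

## Appendix A. Syntomic cohomology, products and completions

**A.1.** For a ring $S$ and $i\ge0$, let $\mathbb F_p(i)(S)$ be the mod $p$ syntomic cohomology of the $p$-completion of $S$ [BL, §7.4]. Put $\Lambda^j(S)=(\wedge^jL_{S/\mathbb Z})\otimes^L_{\mathbb Z}\mathbb F_p$, where $L$ is the cotangent complex. We regard these as functors to the derived $\infty$-category, and use four known facts.

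**(S1)** For fixed $i$, the functor $\mathbb F_p(i)$ is obtained from the functors $\Lambda^j$ by finitely many shifts and cones. Indeed, modulo $p$ the divided Frobenius strictly increases the Nygaard filtration beyond a step depending only on $i$ and $p$. So $\mathbb F_p(i)$ is computed by a finite part of that filtration [AMMN, §5]. Each Nygaard graded piece is built from finitely many $\Lambda^j$ [BL, Remark 5.5.8]. Consequently $\mathbb F_p(i)$ takes a diagram of rings to a limit or colimit diagram whenever all the $\Lambda^j$ do.

**(S2)** If $S$ is $p$-complete, $R\Gamma(S[1/p],\mathbb F_p)$ is naturally the colimit of the $\mathbb F_p(i)(S)$, for $i\in(p-1)\mathbb N$, along multiplication by the class $v_1$ [BM, Theorem 5.1].

**(S3)** If $S$ is moreover regular and without $p$-torsion, the resulting map $H^n\mathbb F_p(i)(S)\to H^n(S[1/p],\mathbb F_p)$ is bijective for $n<i$ [BM, Theorem 1.8].

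**(S4)** If $S$ is perfectoid, $\mathbb F_p(i)(S)$ is by definition the fibre of a map between two discrete groups. So it lies in degrees $0$ and $1$.

**Lemma A.2.** *Let $(S_m)$ be a family of standard algebras with the same number $d$ of coordinates. Let $n\ge2$, and let $\xi_m\in H^n(S_m[1/p],\mathbb F_p)$. There is one integer $e$ such that every $\xi_m$ vanishes over $(S_m)_{(p^e)}[1/p]$.*

*Proof.* Put $\Pi=\prod_mS_m$, and let $t_i\in\Pi$ be the family of $i$-th coordinates. The ring $\Pi_e=\Pi\otimes_{\mathbb Z[t]}\mathbb Z[t^{1/p^e}]$ equals $\prod_m(S_m)_{(p^e)}$. The isomorphisms of Lemma 2.3 pass to products. So the $p$-adic completion $\Pi_\infty$ of $\bigcup_e\Pi_e$ is a perfectoid ring without $p$-torsion.

Thus $\Pi_\infty/p$ is the quotient of a perfect ring by a nonzerodivisor. Its cotangent complex over $\mathbb F_p$, which is also its cotangent complex over the perfect ring $\mathbb F_p[t^{1/p^\infty}]$, is a perfect complex. It is the base change of $L_{(\Pi/p)/\mathbb F_p[t]}$ along the faithfully flat map $\Pi/p\to\Pi_\infty/p$. Hence $L_{(\Pi/p)/\mathbb F_p[t]}$ is perfect. So are $L_{(\Pi/p)/\mathbb F_p}$ and its exterior powers $\Lambda^j(\Pi)$.

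A perfect complex over a product of rings is the product of its base changes to the factors. Each $S_m$ is a localization of $\Pi$. Therefore $\Lambda^j(\Pi)=\prod_m\Lambda^j(S_m)$, and (S1) gives

$$\mathbb F_p(i)(\Pi)=\prod_m\mathbb F_p(i)(S_m).$$

Take $i>n$ divisible by $p-1$. By (S3), the family $(\xi_m)$ comes from a single class in $H^n\mathbb F_p(i)(\Pi)$. The $\Lambda^j$ commute with filtered colimits and are unchanged by $p$-completion. By (S1) and (S4),

$$\varinjlim_eH^n\mathbb F_p(i)(\Pi_e)=H^n\mathbb F_p(i)(\Pi_\infty)=0 .$$

So this class vanishes over some $\Pi_e$, hence over all its factors. ∎

**Lemma A.3.** *Let $Y$ be proper over a special $R$-algebra $A$ with ideal of definition $J\ni p$. Let $(U_a)$ be a finite affine open cover of $Y$, and let $(Z_b)$ be a finite closed cover of $Y_0=V(J\mathcal O_Y)$. For every prime $\ell$,*

$$R\Gamma(Y[1/p],\mathbb F_\ell)=\lim_{I,K}R\Gamma(\widehat{\mathcal O}(U_I,Z_K)[1/p],\mathbb F_\ell),$$

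*where $I$ and $K$ run through the nonempty sets of indices.*

*Proof.* Let $G$ be the derived direct image of $\mathbb F_\ell$ under $Y[1/p]\to Y$.

Suppose that $\ell\ne p$. Completion morphisms of excellent rings are regular. By regular base change and [Gab], the term of index $(I,K)$ is $R\Gamma(U_I\cap Z_K,G)$. The limit is $R\Gamma(Y_0,G)$. By proper base change and [Gab], this is $R\Gamma(Y,G)$, as required.

Suppose that $\ell=p$. By proper base change and [Gab], $R\Gamma(Y,G)=R\Gamma(V(p),G)$. By [Gab] and the theorem of Fujiwara and Gabber [Fuj, 6.6.4], $R\Gamma(U_I\cap V(p),G)$ is the cohomology of $\mathcal O(U_I)^\wedge_p[1/p]$, where $(-)^\wedge_p$ denotes $p$-adic completion. Thus

$$R\Gamma(Y[1/p],\mathbb F_p)=\lim_IR\Gamma(\mathcal O(U_I)_p^\wedge[1/p],\mathbb F_p).$$

Finite limits commute with filtered colimits. By (S2) and (S1), it remains to prove that

$$\lim_I\Lambda^j(\mathcal O(U_I))=\lim_{I,K}\Lambda^j(\widehat{\mathcal O}(U_I,Z_K)). \tag{A.1}$$

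Write $A$ as a quotient of $P=R\langle T\rangle[[S]]$. The ring $P/p$ is the quotient of a ring with a finite $p$-basis by a nonzerodivisor, so $\Lambda^1(P)$ is perfect. As $Y$ is of finite type over $P$, the $\Lambda^j(\mathcal O(U))$ are the sections of a bounded above complex $\mathcal M$ on $Y$ with coherent cohomology.

Put $B=\mathcal O(U_I)$ and $\widehat B=\widehat{\mathcal O}(U_I,Z_K)$. The map $B\to\widehat B$ is flat. Its reduction modulo $p$ has bijective relative Frobenius, because the Frobenius of $B/p$ is finite. So $L_{\widehat B/B}\otimes^L_{\mathbb Z}\mathbb F_p=0$ [GR, 6.5.13], and $\Lambda^j(\widehat B)=\Lambda^j(B)\otimes_B\widehat B$. Hence (A.1) reads

$$R\Gamma(Y,\mathcal M)=\lim_{I,K}\mathcal M(U_I)\otimes_{\mathcal O(U_I)}\widehat{\mathcal O}(U_I,Z_K).$$

Both sides have finite cohomological amplitude in $\mathcal M$, so we may assume that $\mathcal M$ is a coherent sheaf. For a finite $B$-module $M$, the completion along a closed subset $Z$ is $R\operatorname{Hom}_B(R\Gamma_Z(B),M)$. The Mayer–Vietoris sequence for local cohomology therefore shows that the limit over $K$ is the $J$-adic completion of $\mathcal M(U_I)$. The remaining limit over $I$ is the cohomology of the formal completion of $\mathcal M$. It equals $R\Gamma(Y,\mathcal M)$ by the theorem on formal functions, since $Y$ is proper and $A$ is complete. ∎
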